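\documentclass[a4paper,11pt]{article}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\Fc}{\mathcal{F}_{\mathrm{cvx}}}
\newcommand{\eps}{\varepsilon}
\newcommand{\av}[1]{\langle #1\rangle}

\title{Rigid and flexible densities\\ in Ulam's planar floating body problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Ulam asked whether a homogeneous body that floats in equilibrium in every position must be round. We study the planar problem at a prescribed density. For almost every density, we show that a non-circular solution with real-analytic boundary exists. For convex bodies the answer is different: the densities at which the disc is the only solution form a nowhere dense set of positive measure. More precisely, the densities below $x$ admitting a non-circular convex solution have measure of order $x^{4/3}$. To our knowledge, uniqueness among convex bodies was not known for any density. The existence results come from theta functions on a non-maximal real curve of genus~1, controlled uniformly as the genus drops to zero. Uniqueness is obtained by showing that every non-circular convex solution of small density lies near one of these degenerations.
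\end{abstract}

\section{Introduction}\label{sec:intro}

Consider a planar \emph{body} $K$, that is, the closure of a bounded Jordan domain, and a \emph{density} $\delta\in(0,1)$. For every $\omega\in\RR$, there is a unique line of direction $e^{i\omega}$ that has a part of $K$ of area $\delta|K|$ on its right. This line is the \emph{waterline}, this part is the \emph{submerged part}, and we denote its centroid by $c(\omega)$. Let $c_K$ be the centroid of $K$. We say that $K$ \emph{floats} at density $\delta$ if it is in equilibrium in every position:
\[
\forall\,\omega\in\RR,\quad c(\omega)-c_K\ \text{ is orthogonal to }\ e^{i\omega}.
\]
Discs float at every density. Problem 19 of the Scottish Book~\cite{Scottish}, due to Ulam, asks whether round bodies are the only ones that do so. Let $\F$, resp.\ $\Fc$, be the set of densities at which some non-circular body, resp.\ some non-circular convex body, floats. Both sets are invariant under $\delta\mapsto1-\delta$, as one sees by exchanging the submerged and emerged parts.

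\paragraph{Historical perspective: floating bodies in the plane.}
Auerbach~\cite{Auerbach} showed that the waterline of a convex floating body has constant length and cuts off a constant fraction of the perimeter, called the \emph{perimetral density}. He also constructed non-circular solutions at $\delta=\frac12$. In higher dimensions, Ryabogin~\cite{Ryabogin} found non-spherical convex solutions at the same density.

Other densities were reached by Wegner~\cite{Wegner1,Wegner2}, first by perturbation theory and then with elliptic functions; see also V\'arkonyi~\cite{Varkonyi}. Wegner's bodies have $m$-fold symmetry and branch off the disc at the roots of $\tan m\alpha=m\tan\alpha$. Tabachnikov~\cite{Tabachnikov} met the same equation when studying bicycle tracks, and Bor, Levi, Perline and Tabachnikov~\cite{BLPT} related these curves to the filament equation.

Much less is known about uniqueness. Montejano~\cite{Montejano} treated the limiting case of density zero. The disc is also known to be the only solution for a few rational \emph{perimetral} densities, such as $\frac13,\frac14,\frac15,\frac25$~\cite{BMO,Tabachnikov}. These results do not fix $\delta$, since the relation between the two densities depends on the unknown body. To our knowledge, two basic questions were open. How large is the set of densities admitting a non-circular solution? Is there even one density at which the disc is the only convex solution?

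\paragraph{Main contributions.} We answer both questions. Below, $|\cdot|$ denotes outer Lebesgue measure.

\begin{thm}\label{thm:main}\leavevmode
\begin{enumerate}
\item The set $\F$ contains an open subset of $(0,1)$ of full measure. On this subset, the bodies can be chosen star-shaped with real-analytic boundary.
\item The set $\Fc$ contains an open and dense subset of $(0,1)$.
\item There are constants $0<c<C$ such that, for every $x\in(0,\frac12)$,
\[
c\,x^{4/3}\leq|\Fc\cap(0,x)|\leq C\,x^{4/3}.
\]
\end{enumerate}
In particular, the densities at which the disc is the only convex floating body form a nowhere dense set of positive measure, which has Lebesgue density one at $0$ and at $1$.
\end{thm}

The upper bound in Point 3 comes from an arithmetic criterion. Set
\begin{equation}\label{equ:Delta_D}
\Delta(a)=\frac{2a-\sin2a}{2\pi},\qquad D_m(a)=m\sin a\cos ma-\cos a\sin ma,
\end{equation}
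so that $\Delta(a)$ is the density of a disc whose submerged arc has angle $2a$. Theorem~\ref{thm:rigidity} states that, for an absolute constant $C_*$ and for $a$ small enough, the disc is the only convex body floating at density $\Delta(a)$ as soon as
\[
\forall\,m\geq 3/a,\quad |D_m(a)|>C_*\,a^2(ma)^{-1/4}.
\]

Our genus~1 construction resembles the method by which de Tili\`ere and Rey~\cite{dTR} classify frustrated Ising models in genus~1. Following Fock~\cite{Fock}, they write the model with theta functions on a torus, and then read off from the real structure and the central symmetry which parameters can occur. They call the degeneration to genus 0 an \emph{algebraic phase transition}. Two real forms appear in their analysis. One is maximal, with modular parameter $\tau\in i\RR$. The other is not, has $\tau\in\frac12+i\RR$, and involves a shift by a quarter period. The Ising model selects the first. Floating bodies near the disc select the second, and the disc is the genus 0 point. We borrow their term for the degeneration; no dimer model appears below.

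The curves obtained in this way are Wegner's, in different notation, and we claim no novelty for them. Point 2 is also close to what his expansions at fixed $m$ suggest. The new input on the existence side is a description of the algebraic phase transition that is uniform over all branches. It gives Point 1 and the lower bound in Point 3. The upper bound concerns arbitrary convex bodies, with no assumption of symmetry, smoothness, or closeness to a disc. It is proved by a small divisor argument, in which convexity supplies the regularity that the small divisors lose.

Some questions remain.
\begin{enumerate}
\item Theorem~\ref{thm:main} does not decide each individual density. In particular, we do not know whether $\F=(0,1)$.
\item The smallness threshold in Theorem~\ref{thm:rigidity} comes from a compactness argument and is not explicit.
\item We prove no uniqueness statement for densities bounded away from $0$ and $1$.
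\end{enumerate}

\paragraph{Outline of the paper.} Section~\ref{sec:background} recalls the geometry of waterlines and gives a Fourier formula for the density. Section~\ref{sec:genus1} constructs the genus 1 bodies and computes their density near the algebraic phase transition. Section~\ref{sec:rigidity} derives four successive necessary conditions on a convex floating body of small density. Section~\ref{sec:proof} assembles the proof of Theorem~\ref{thm:main}.

\section{Background}\label{sec:background}

Boundary curves $\gamma$ are positively oriented, scaled to have length $2\pi$, and parameterized by arc length $s$. We write $\gamma'=e^{i\theta}$. For a $2\pi$-periodic function $f$, we denote by $\av f$ its mean, by $f_m=\av{fe^{-ims}}$ its Fourier coefficients, and we set $\|f\|=\av{|f|^2}^{1/2}$. The notation $X\lesssim Y$ means $X=O(Y)$, and $X\asymp Y$ means $X\lesssim Y\lesssim X$.

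\subsection{Waterlines}

The two lemmas of this section are classical~\cite{Auerbach,Tabachnikov}. We include proofs to fix the regularity. Both rely on Dupin's formulas. Suppose that the waterline is a chord of length $2\ell(\omega)$ with midpoint $z(\omega)$. Differentiating the area and the first moment of the submerged part gives
\begin{equation}\label{equ:Dupin}
z'(\omega)\in\RR\,e^{i\omega},\qquad c'(\omega)=\frac{2\ell(\omega)^3}{3\delta|K|}\,e^{i\omega}.
\end{equation}

\begin{lem}\label{lem:necessary}
Let $K$ be a convex floating body. Then $\theta$ is Lipschitz. There are constants $\alpha,\ell>0$ and Lipschitz functions $\omega(s)$ and $\beta(s)\in(0,\pi)$ such that the submerged arcs are the arcs $\gamma([s-\alpha,s+\alpha])$, and
\begin{equation}\label{equ:chord}
\gamma(s+\alpha)-\gamma(s-\alpha)=2\ell e^{i\omega},\qquad\theta(s\pm\alpha)=\omega\pm\beta,\qquad\ell\omega'=\sin\beta,\qquad|\beta'|\leq\omega'.
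\end{equation}
\end{lem}

\begin{proof}
All waterlines meet a fixed compact subset of the interior of $K$, so their endpoints $z\pm\ell e^{i\omega}$ are Lipschitz in $\omega$. Since $K$ floats, $c(\omega)-c_K=-iR(\omega)e^{i\omega}$ with $R$ real. Comparing with~\eqref{equ:Dupin} shows that $R$, and hence $\ell$, is constant.

Write $z'=g(\omega)e^{i\omega}$ with $g$ real. The endpoints have velocities $(g\pm i\ell)e^{i\omega}$. Their speeds are equal, so the submerged arc has constant length $2\alpha$. With $\beta=\arg(g+i\ell)$, we obtain the first three identities almost everywhere. Finally, $\theta$ is non-decreasing and $\theta(s+\alpha)+\theta(s-\alpha)=2\omega(s)$. Hence $\theta$ is Lipschitz and $\omega'\pm\beta'\geq0$.
\end{proof}

\begin{lem}\label{lem:sufficient}
Let $\gamma$ be a smooth Jordan curve such that $\gamma(s+2\pi/m)=e^{2i\pi/m}\gamma(s)$ for some $m\geq2$. Suppose that the chord from $\gamma(s-\alpha)$ to $\gamma(s+\alpha)$ has constant length $2\ell$, and that its line meets $\gamma$ only at these two points, transversally. Then these chords cut off a constant fraction $\delta$ of the area, and the body floats at density $\delta$.
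\end{lem}

\begin{proof}
Let $\omega(s)$ be the direction of the chord. Its length is constant, so the angles $\theta(s\pm\alpha)-\omega$ have the same cosine. They have opposite signs, so they are equal to $\pm\beta$ with $\beta\in(0,\pi)$. It follows that $\ell\omega'=\sin\beta>0$ and that the midpoint moves along the chord. Thus the area cut off is constant, and the chords are the waterlines. By~\eqref{equ:Dupin}, $c(\omega)=O-iRe^{i\omega}$ for a point $O$ and a constant $R$. The rotation fixes both $O$ and $c_K$, so that $O=c_K$.
\end{proof}

\subsection{The density in Fourier variables}

\begin{lem}\label{lem:density}
In the setting of either lemma, set $W_j=j\sin2\alpha-\sin2j\alpha$. Then
\begin{equation}\label{equ:density}
\delta-\Delta(\alpha)=\frac{\sum_j|\gamma_j|^2\,W_j}{2\pi\sum_jj|\gamma_j|^2}.
\end{equation}
\end{lem}

\begin{proof}
We have $|K|=\pi\sum_jj|\gamma_j|^2$. The submerged area is
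\[
\tfrac12\int_{s-\alpha}^{s+\alpha}\Im(\bar\gamma\gamma')+\tfrac12\Im\bigl(\bar\gamma(s+\alpha)\gamma(s-\alpha)\bigr).
\]
Averaging over $s$ gives $\delta|K|=\sum_j|\gamma_j|^2(j\alpha-\frac12\sin2j\alpha)$, which is~\eqref{equ:density}.
\end{proof}

\subsection{Critical angles}

For $m\geq2$ and $a\in(0,\frac\pi2)$, write $D_m(a)=R\cos\Phi$, where
\begin{equation}\label{equ:phase}
R^2=m^2\sin^2a+\cos^2a,\qquad\Phi=ma+\arctan\frac{\cot a}m,\qquad\frac{d\Phi}{da}=m(1-R^{-2})>0.
\end{equation}
The phase $\Phi$ increases from $\frac\pi2$ to $\frac{m\pi}2$.

\begin{defi}
For every integer $1\leq l<\frac{m-1}2$, the \emph{critical angle} $\alpha_{m,l}$ is the zero of $D_m$ at which $\Phi=(l+\frac12)\pi$.
\end{defi}

If $\alpha_0=\alpha_{m,l}$ and $\xi_0=m\alpha_0$, then
\begin{equation}\label{equ:critical}
\cot\xi_0=\frac{\cot\alpha_0}m\leq\frac1{\xi_0},\qquad0<(l+\tfrac12)\pi-\xi_0\leq\frac1{\xi_0},\qquad\xi_0>4.
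\end{equation}

\section{Real floating bodies in genus 1}\label{sec:genus1}

In Section~\ref{sec:param}, we parameterize the boundary by theta functions, and reduce the floating condition to two equations on the parameters. In Section~\ref{sec:transition}, we solve these equations near genus 0, uniformly in the branch.

\subsection{Parameterization}\label{sec:param}

We use the Jacobi theta functions $\vartheta_1,\vartheta_2$ and $\vartheta=\vartheta_3$ of nome $q=e^{i\pi\tau}$, with the conventions of~\cite[Chapter 20]{DLMF}. In particular,
\[
\vartheta(z)=\sum_{n\in\ZZ}q^{n^2}e^{2inz},\qquad\vartheta(z+\pi)=\vartheta(z),\qquad\vartheta(z+\pi\tau)=q^{-1}e^{-2iz}\vartheta(z).
\]
Modulo periods, the only zero of $\vartheta$ is $z_0=\frac\pi2(1+\tau)$, and it is simple. Set $p=q^2$ and
\[
T(y)=\cos y\,\prod_{n\geq1}(1+2p^n\cos2y+p^{2n}).
\]
Up to non-zero constant factors, $\vartheta(z_0+y)$ is equal to $e^{-iy}\vartheta_1(y)$, and $\vartheta_1(\frac\pi2+y)=\vartheta_2(y)$ is equal to $T(y)$.

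We take the non-maximal real form: $q=i\rho$ with $\rho>0$ small, so that $\tau\in\frac12+i\RR$ and $p=-\rho^2$. Then $\overline{\vartheta(z)}=\vartheta(\bar z+\frac\pi2)$. For $t\in(0,1)$, the quarter-period shift $w=\frac\pi4+\frac{it}2$ therefore satisfies
\begin{equation}\label{equ:reality}
\forall\,x\in\RR,\quad\overline{\vartheta(x+w)}=\vartheta(x-w).
\end{equation}
Fix an integer $m\geq2$, and define the closed curve
\begin{equation}\label{equ:curve}
\Gamma(s)=e^{is}\,\frac{\vartheta(x+3w)}{\vartheta(x-w)},\qquad x=\frac{ms}2.
\end{equation}
It satisfies $\Gamma(s+2\pi/m)=e^{2i\pi/m}\Gamma(s)$.

\begin{prop}\label{prop:param}
Suppose that $t$ and $\alpha\in\RR$ satisfy
\begin{equation}\label{equ:conditions}
\frac{iT'(it)}{T(it)}=\frac1m,\qquad e^{i\alpha}\,T(m\alpha+it)=e^{-i\alpha}\,T(m\alpha-it).
\end{equation}
Then, for some constant $C\neq0$,
\begin{equation}\label{equ:tangent}
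\Gamma'(s)=Ce^{is}\,\frac{\vartheta(x+w)^2}{\vartheta(x-w)^2}.
\end{equation}
Moreover, $|\Gamma'(s)|$ and $|\Gamma(s+\alpha)-\Gamma(s-\alpha)|$ are constant.
\end{prop}

\begin{proof}
Let $L=\vartheta_1'/\vartheta_1$ and $x=z_0-w+y$. Then
\[
\frac{d\log\Gamma}{dx}=\frac{2i}m+L(y+2w)-L(y-2w).
\]
This is an elliptic function of order 2. It is even in $y$, because the central symmetry $y\mapsto-y$ exchanges its two poles and $L$ is odd. Since $2w=\frac\pi2+it$, its value at $y=0$ is $\frac{2i}m+2\frac{T'(it)}{T(it)}$, which vanishes by the first condition. This zero is double, so the function is a multiple of
\[
\frac{\vartheta(x+w)^2}{\vartheta(x+3w)\vartheta(x-w)}.
\]
This proves~\eqref{equ:tangent}, and the speed is constant by~\eqref{equ:reality}.

Next, let $x_\pm=x\pm m\alpha/2$. We have
\[
\Gamma(s+\alpha)-\Gamma(s-\alpha)=\frac{e^{is}Z(x)}{\vartheta(x_+-w)\vartheta(x_--w)},
\]
where
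\[
Z(x)=e^{i\alpha}\vartheta(x_++3w)\vartheta(x_--w)-e^{-i\alpha}\vartheta(x_-+3w)\vartheta(x_+-w).
\]
The function $Z$ has the same multipliers as $\vartheta(x_++w)\vartheta(x_-+w)$. At $x_+=z_0-w$, it is a multiple of $e^{i\alpha}\vartheta_1(2w+m\alpha)-e^{-i\alpha}\vartheta_1(2w-m\alpha)$, which vanishes by the second condition. Hence $Z(x)/\bigl(\vartheta(x_++w)\vartheta(x_-+w)\bigr)$ is an elliptic function with at most one simple pole, and is constant. By~\eqref{equ:reality}, the chord has constant length.
\end{proof}

\begin{rem}
Identity~\eqref{equ:reality} also holds in the maximal real form, with $q$ real and $w=\frac{it}2$. At $q=0$, the first condition then becomes $\coth t=\frac1m$, which has no real solution. In the non-maximal form it reads $\tanh t=\frac1m$.
\end{rem}

We will need the Fourier coefficients of $\Gamma$. They are supported on $1+m\ZZ$.

\begin{lem}\label{lem:coefficients}
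For $n\geq1$, the ratios $c_{\pm n}=|\Gamma_{1\pm mn}/\Gamma_1|^2$ are given by
\begin{equation}\label{equ:cn}
c_{\pm n}=4\sinh^2(2t)\,\frac{(-p)^n\,e^{\pm(2n-4)t}}{(1-p^ne^{\mp4t})^2}.
\end{equation}
\end{lem}

\begin{proof}
We have $\Gamma(s)=e^{is}H(x-w)$, where $H(z)=\vartheta(z+2it)/\vartheta(z)$. This function is $\pi$-periodic and satisfies $H(z+\pi\tau)=e^{4t}H(z)$. Write $H=\sum_nH_ne^{2inz}$ near the real axis, and integrate $H(z)e^{-2inz}$ around a period parallelogram. The only pole is $z_0$, so that $H_n(1-e^{4t}q^{-2n})$ is a constant multiple of $(-q)^{-n}$. Therefore $|\Gamma_{1+mn}|=|H_n|e^{nt}$ is proportional to $e^{nt}/|q^{-n}e^{2t}-q^ne^{-2t}|$, for all $n\in\ZZ$. This gives~\eqref{equ:cn}.
\end{proof}

\subsection{The algebraic phase transition}\label{sec:transition}

At $p=0$ the curve $\Gamma$ is a circle, and~\eqref{equ:conditions} reads $\tanh t=\frac1m$, $D_m(\alpha)=0$. So a branch starts at every critical angle. Along such a branch, define $\delta(p)$ by inserting~\eqref{equ:cn} in~\eqref{equ:density}:
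\begin{equation}\label{equ:delta_p}
\delta(p)=\Delta(\alpha)+\frac{\sum_{n\neq0}c_nW_{1+mn}}{2\pi\bigl(1+\sum_{n\neq0}(1+mn)c_n\bigr)}.
\end{equation}
This expression makes sense for complex $p$.

\begin{prop}\label{prop:transition}
Fix $\eta>0$. There are $m_0,p_0>0$ such that the following holds for every $m\geq m_0$ and every critical angle $\alpha_0=\alpha_{m,l}\leq\frac\pi2-\eta$, with constants depending only on $\eta$. Equations~\eqref{equ:conditions} have a solution $t(p),\alpha(p)$, holomorphic for $|p|\leq p_0$ and real for real $p$, such that $mt\asymp1$ for real $p$, and
\begin{equation}\label{equ:expansion}
\alpha(p)=\alpha_0+O\Bigl(\frac{|p|}{m^2\alpha_0}\Bigr),\qquad\delta(p)=\Delta(\alpha_0)+\kappa p+O\Bigl(\frac{\alpha_0|p|^2}{m^2}\Bigr),\qquad\kappa\asymp\frac{\alpha_0}{m^2}.
\end{equation}
\end{prop}

\begin{proof}
Write $T(y)=\cos y\;e^{Q(y)}$. For $|\Im y|\leq2$ and $p$ small, $Q$ is holomorphic, even and $\pi$-periodic, and $Q(y)=2p\cos2y+O(p^2)$.

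\underline{The parameter $t$}. The first condition is $\tanh t+iQ'(it)=\frac1m$, where $iQ'(it)=4p\sinh2t+O(p^2t)$. Solve it for the unknown $mt$. On a disc in $p$ independent of $m$, this gives a holomorphic solution $mt=1+O(p)+O(m^{-2})$. At $p=0$ we have $\sinh2t=\frac{2m}{m^2-1}$, so that
\begin{equation}\label{equ:tanh}
m\tanh t=1-\frac{8m^2}{m^2-1}\,p+O(p^2).
\end{equation}

\underline{The parameter $\alpha$}. Let $\xi=m\alpha$ and $B=\frac1{2i}\bigl(Q(\xi+it)-Q(\xi-it)\bigr)$. The second condition is equivalent to
\[
\cot\xi=\tanh t\,\cot(\alpha+B).
\]
The function $B$ vanishes at $t=0$ and at $\xi\in\frac\pi2\ZZ$. Hence $B=O(pt\sin2\xi)$, and $B=-2p\sin2\xi\sinh2t+O(p^2)$.

Put $\xi=\xi_0+\zeta/\xi_0$, with $\xi_0=m\alpha_0$ and $|\zeta|\leq\frac12$. By~\eqref{equ:critical}, we have $\cot\xi=O(1/\xi_0)$, $\alpha=\alpha_0(1+\zeta/\xi_0^2)$ and $B=O(p\alpha_0/\xi_0^2)$. Thus
\[
\Psi(\zeta,p)=\xi_0\bigl(\cot\xi-\tanh t\,\cot(\alpha+B)\bigr)
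\]
is holomorphic and uniformly bounded on a fixed polydisc, and $\Psi(0,0)=0$. From $m\cot\xi_0=\cot\alpha_0$, we get $m^2/\sin^2\xi_0=m^2-1+1/\sin^2\alpha_0$. Together with~\eqref{equ:tanh}, this gives
\[
\partial_\zeta\Psi(0,0)=-(1-m^{-2}),\qquad\partial_p\Psi(0,0)=8\xi_0\sin\xi_0\cos\xi_0.
\]
The implicit function theorem therefore applies uniformly, and yields a solution $\zeta(p)=O(p)$. This is the first estimate in~\eqref{equ:expansion}. Moreover,
\begin{equation}\label{equ:alpha_prime}
\alpha'(0)=\frac{8m\sin\xi_0\cos\xi_0}{m^2-1}\asymp\frac1{m^2\alpha_0},
\end{equation}
since $\cot\xi_0\asymp1/\xi_0$ when $\alpha_0\leq\frac\pi2-\eta$.

\underline{The density}. By~\eqref{equ:cn}, for some constant $C$,
\[
c_n+c_{-n}=O\bigl(m^{-2}(C|p|)^n\bigr),\qquad c_n-c_{-n}=O\bigl(m^{-3}(C|p|)^n\bigr).
\]
Since $\Im\xi$ is bounded and $\xi_0>4$, we also have
\begin{align*}
W_{1+mn}+W_{1-mn}&=2\sin2\alpha\,(1-\cos2n\xi)=O(\alpha_0C^n),\\
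W_{1+mn}-W_{1-mn}&=2mn\sin2\alpha-2\cos2\alpha\sin2n\xi=O(m\alpha_0C^n).
\end{align*}
Pairing $n$ with $-n$ shows that the fraction in~\eqref{equ:delta_p} is $O(\alpha_0/m^2)$, for $|p|\leq p_0$ and $p_0$ small. As $\Delta'(a)=\frac2\pi\sin^2a$, we also have $\Delta(\alpha)-\Delta(\alpha_0)=O(\alpha_0/m^2)$. After halving $p_0$, Cauchy's estimates give the second expansion in~\eqref{equ:expansion}, with $\kappa=\delta'(0)$.

It remains to compute $\kappa$. At $p=0$ we have $e^{2t}=\frac{m+1}{m-1}$. Hence $(1+m)^2c_1$ and $(1-m)^2c_{-1}$ agree to first order in $p$, and the linear term of the fraction in~\eqref{equ:delta_p} is a multiple of
\[
\frac{W_{1+m}}{(m+1)^2}+\frac{W_{1-m}}{(m-1)^2}=-\frac{2\sin2\alpha_0}{m^2-1}-\frac{\sin(2\xi_0+2\alpha_0)}{(m+1)^2}+\frac{\sin(2\xi_0-2\alpha_0)}{(m-1)^2}.
\]
The relation $D_m(\alpha_0)=0$ gives $\sin(\xi_0\pm\alpha_0)=(m\pm1)\sin\alpha_0\cos\xi_0$. So the last two terms add up to
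\[
\frac{4\sin\alpha_0\cos\xi_0\,(\cos\xi_0\cos\alpha_0+m\sin\xi_0\sin\alpha_0)}{m^2-1}=\frac{2\sin2\alpha_0}{m^2-1},
\]
and the linear term vanishes. Thus $\kappa=\Delta'(\alpha_0)\alpha'(0)$, and~\eqref{equ:alpha_prime} concludes the proof.
\end{proof}

We now check that these curves bound floating bodies.

\begin{prop}\label{prop:intervals}
Fix $\eta>0$. There is $c>0$ such that, for all large $m$ and every critical angle $\alpha_0=\alpha_{m,l}\leq\frac\pi2-\eta$:
\begin{enumerate}
\item the open interval of length $c\,\alpha_0/m^4$ with right endpoint $\Delta(\alpha_0)$ is contained in $\Fc$;
\item if also $\alpha_0\geq\eta$, the open interval of length $c/m^2$ with right endpoint $\Delta(\alpha_0)$ is contained in $\F$, and is realized by star-shaped bodies with real-analytic boundary.
\end{enumerate}
\end{prop}

\begin{proof}
Take $p=-\rho^2$ in Proposition~\ref{prop:transition}, and rescale $\Gamma$ to unit speed. By~\eqref{equ:tangent}, up to a rotation, its tangent angle is $s+\phi(s)$ with $\phi=4\arg\vartheta(x+w)$. We have $|\phi|\lesssim\rho$ and $|\phi'|\lesssim m\rho$. The function $\phi$ is not constant, since $\vartheta(x+w)/\vartheta(x-w)$ has poles. So the curve is not a circle.

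If $m\rho$ is below a small constant, the curvature is positive, and the curve is strictly convex. Suppose instead that $\alpha_0\geq\eta$ and that $\rho$ is below a small constant depending on $\eta$. Then the curve is $C^1$-close to a unit circle. It is therefore a star-shaped Jordan curve, and the line through $\Gamma(s-\alpha)$ and $\Gamma(s+\alpha)$ meets it at these two points only, transversally.

In both cases, Proposition~\ref{prop:param} and Lemmas~\ref{lem:sufficient} and~\ref{lem:density} show that the body floats at density $\delta(p)$. By~\eqref{equ:expansion}, for $p_1$ small, the values of $\delta$ on $(-p_1,0)$ cover the interval $(\Delta(\alpha_0)-\frac12\kappa p_1,\Delta(\alpha_0))$. We take $p_1\asymp m^{-2}$ in the first case and $p_1\asymp1$ in the second.
\end{proof}

\section{Convex floating bodies of small density}\label{sec:rigidity}

The aim of this section is to prove that, at small density, a non-circular convex body can float only near an algebraic phase transition.

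\begin{thm}\label{thm:rigidity}
There are absolute constants $\delta_*,C_*>0$ with the following property. If a non-circular convex body floats at a density $\delta=\Delta(a)<\delta_*$, then there is an integer $m\geq3/a$ such that
\begin{equation}\label{equ:near_critical}
|D_m(a)|\leq C_*\,a^2(ma)^{-1/4}.
\end{equation}
\end{thm}

Throughout this section, $K$ is a convex floating body, with the notation of Lemma~\ref{lem:necessary}. All implicit constants are absolute, and $\delta$ is small enough. Averaging~\eqref{equ:chord} gives $\av\beta=\alpha$ and $\av{\sin\beta}=\ell$. We set
\[
v=\frac\beta\alpha-1,\qquad\eps=\|v\|,\qquad\nu=\eps\|v\|_\infty,\qquad\xi_m=|m|\alpha,
\]
and call $\xi_m$ the \emph{frequency} of the mode $m$. Note that $\av v=0$.

\subsection{A priori bounds: Necessary Conditions I}

\begin{lem}\label{lem:apriori}
We have $\alpha\lesssim\delta^{1/4}$ and $\alpha\cos\alpha\leq\ell\leq\alpha$. Moreover,
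\begin{equation}\label{equ:apriori}
\|v\|_\infty\lesssim1,\qquad\|\theta'\|_\infty\lesssim1,\qquad\sum_m\xi_m^2|v_m|^2\lesssim1.
\end{equation}
\end{lem}

\begin{proof}
Take a diameter of $K$, of length $d\leq\pi$, and a waterline perpendicular to it. Let $k$ be the depth of the submerged part. This part contains a copy of $K$ scaled by $k/d$, so that $k\leq d\sqrt\delta$. It also lies in the disc of radius $d$ centered at the far end of the diameter, hence in a rectangle with sides $k$ and $2\sqrt{2dk}$. Comparing perimeters gives $\alpha\lesssim\delta^{1/4}$.

For every $s$,
\begin{equation}\label{equ:length}
2\ell=\int_{-\alpha}^\alpha\cos\bigl(\theta(s+y)-\omega(s)\bigr)\,dy,\qquad|\theta(s+y)-\omega(s)|\leq\beta(s).
\end{equation}
Choosing $s$ with $\beta(s)=\alpha$ gives $\alpha\cos\alpha\leq\ell\leq\alpha$.

Now choose $s$ where $\beta$ attains its maximum $\beta_*$. By~\eqref{equ:chord}, $\theta'\leq2\beta_*/\ell\leq4\beta_*/\alpha$. So the angle in~\eqref{equ:length} lies in $[\beta_*/2,\beta_*]$ for $y\in[\frac78\alpha,\alpha]$. It follows that $\alpha\beta_*^2\lesssim\alpha-\ell\lesssim\alpha^3$, that is, $\beta_*\lesssim\alpha$. This proves the first two bounds in~\eqref{equ:apriori}. The third follows from $|\beta'|\leq\omega'\lesssim1$.
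\end{proof}

\subsection{Sparsity of resonances: Necessary Conditions II}

Define the function $N$ by $\sin\beta=\sin\alpha+\alpha v\cos\alpha-\alpha^3N$. Then
\begin{equation}\label{equ:N}
N=P(v)+O(\alpha^2v^2),\quad\text{where }P(v)=\frac{v^2}2+\frac{v^3}6;\qquad\|N\|\lesssim\nu;\qquad\ell=\sin\alpha-\alpha^3\av N.
\end{equation}
By~\eqref{equ:chord},
\[
\beta(s+\alpha)+\beta(s-\alpha)=\omega(s+\alpha)-\omega(s-\alpha)=\frac1\ell\int_{s-\alpha}^{s+\alpha}\sin\beta.
\]
In Fourier variables, this reads
\begin{equation}\label{equ:main}
(\ell m\cos m\alpha-\cos\alpha\sin m\alpha)\,v_m=-\alpha^2\sin(m\alpha)\,N_m.
\end{equation}

For $m>0$, write the factor on the left as $R_m\cos\Phi_m$, where $R_m\asymp1+\xi_m$ and
\[
\Phi_m=\xi_m+\arctan\frac k{\xi_m},\qquad k=\frac{\alpha\cos\alpha}\ell=1+O(\alpha^2).
\]
Set $\Phi_{-m}=\Phi_m$. A mode $m$ is \emph{low} if $\xi_m<\frac1{10}$. It is \emph{resonant} if $\xi_m\geq4$ and $|\cos\Phi_m|<\alpha/4$. We split
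\[
v=u+r+h,
\]
where $u$ collects the low modes, $r$ the resonant ones, and $h$ all the others. Let $\sigma=\av{r^2}$.

\begin{lem}\label{lem:sparse}
We have
\begin{equation}\label{equ:h_r}
\|h\|\lesssim\alpha\nu,\qquad\sum_m|h_m|\lesssim\alpha^{1/2}\nu,\qquad\sum_m|r_m|\lesssim\eps^{1/2}.
\end{equation}
Moreover, there is a function $E$ with $\|E\|\lesssim\alpha\nu$ such that, for every low mode $m$, including $m=0$,
\begin{equation}\label{equ:low_N}
N_m=\Bigl(P(u)+\frac\sigma2(1+u)+E\Bigr)_m.
\end{equation}
\end{lem}

\begin{proof}
The function $\xi+\arctan(1/\xi)$ is increasing and tends to $\frac\pi2$ at $0$. It maps $[\frac1{10},4]$ into a compact subset of $(\frac\pi2,\frac{3\pi}2)$. So $|\cos\Phi_m|\gtrsim\alpha$ for every mode of $h$, and~\eqref{equ:main} gives $|h_m|\lesssim\alpha|N_m|/\xi_m$. The first two bounds follow, using Cauchy--Schwarz and $\sum_{\xi_m\geq1/10}\xi_m^{-2}\lesssim1/\alpha$.

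For $\xi_m\geq4$, consecutive phases $\Phi_m$ differ by at least $0.9\,\alpha$. Hence, for every $l\geq1$, there is at most one positive resonant mode with $\Phi_m$ close to $(l+\frac12)\pi$. Its frequency is within $\frac14$ of $(l+\frac12)\pi$, because $\arctan\frac14<\frac14$. Separating $l\leq L$ from $l>L$ and using~\eqref{equ:apriori}, we get $\sum|r_m|\lesssim L^{1/2}\eps+L^{-1/2}$ for every $L\geq1$. Optimizing in $L$ gives the third bound.

In particular $u,r,h$ are bounded, and $E=N-P(u+r)$ satisfies $|E|\lesssim|h|+\alpha^2v^2$. So $\|E\|\lesssim\alpha\nu$. It remains to find the low modes of $P(u+r)$. The frequencies of $u$ and $u^2$ are below $\frac15$, while those of $r$ are at least $4$. Those of $r^2-\sigma$ are at least $\pi-\frac12$. A signed sum of three odd multiples of $\frac\pi2$ is again such a multiple, so the frequencies of $r^3$ are at least $\frac\pi2-\frac34$. Therefore none of
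\[
ur,\qquad u^2r,\qquad r^2-\sigma,\qquad u(r^2-\sigma),\qquad r^3
\]
has a low mode. This proves~\eqref{equ:low_N}.
\end{proof}

\subsection{Low modes: Necessary Conditions III}

Rotate $K$ so that $\theta=s+\phi(s)$ with $\av\phi=0$. By~\eqref{equ:chord}, for $m\neq0$,
\begin{equation}\label{equ:phi}
i\sin(m\alpha)\,\phi_m=\alpha v_m,\qquad e^{im\alpha}\phi_m=\alpha v_m+\frac{\alpha v_m\cos\alpha-\alpha^3N_m}{im\ell}.
\end{equation}
The second identity implies
\begin{equation}\label{equ:phi_bound}
|\phi_m|\lesssim\alpha|v_m|+\frac{|v_m|+\alpha^2|N_m|}{|m|},\qquad\text{and hence}\qquad\|\phi\|\lesssim\|u\|+\alpha\eps.
\end{equation}
In particular, $K$ is a disc if $\eps=0$.

\begin{lem}\label{lem:low}
We have $\sum_m|u_m|\lesssim\alpha\nu$. As a consequence,
\begin{equation}\label{equ:consequences}
\|v\|_\infty\lesssim\eps^{1/2},\qquad\nu\lesssim\eps^{3/2},\qquad\|\phi\|\lesssim\alpha\eps,\qquad\|\phi\|_\infty\lesssim\alpha\eps^{1/2}.
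\end{equation}
\end{lem}

\begin{proof}
Let $m\neq0$ be low. Divide~\eqref{equ:main} by $-\alpha^2\sin m\alpha$ and use the value of $\ell$ in~\eqref{equ:N}:
\[
\bigl(\lambda_m+\av N\,m\alpha\cot m\alpha\bigr)u_m=N_m,\qquad\lambda_m=\frac{\sin\alpha}{\alpha^3}\,(\alpha\cot\alpha-m\alpha\cot m\alpha).
\]
The Taylor series of $y\cot y$ shows that $\lambda_m\geq\frac14(m^2-1)$, and that $\lambda_m\to\frac13(m^2-1)$ as $\alpha\to0$ with $m$ fixed. Now insert~\eqref{equ:low_N} on both sides. The terms $\frac\sigma2u_m$ cancel, and we obtain
\begin{equation}\label{equ:low}
\bigl(\lambda_m+O(m^2\alpha^2)\bigr)u_m=P(u)_m-\av{P(u)}u_m+E_m-\av Eu_m.
\end{equation}
Since $u$ is bounded, this gives $\|u''\|\lesssim1$.

\underline{Step 1: $\|u\|_\infty$ tends to $0$ with $\delta$, uniformly in $K$}. Take a sequence of bodies with $\delta\to0$, so that $\alpha\to0$. Along a subsequence, $u$ converges uniformly to a function $u_*$ of mean zero. We must show that $u_*=0$. Passing to the limit in~\eqref{equ:low} gives
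\[
-\tfrac13(u_*''+u_*)=P(u_*)-\av{P(u_*)}(1+u_*).
\]
In terms of $b=1+u_*$, this is the equation of an elastic curve:
\begin{equation}\label{equ:elastica}
b''+\tfrac12b^3=\mu b,\qquad\text{for a constant }\mu.
\end{equation}
By the first identity in~\eqref{equ:phi}, every Fourier coefficient of $\theta'$ converges to that of $b$. As $\theta'$ is bounded and non-negative, $\theta$ converges uniformly to a primitive of $b$, and $b\geq0$. So $b$ is the curvature of a closed convex curve of length $2\pi$. A zero of $b$ would be a double zero, and would force $b\equiv0$ by~\eqref{equ:elastica}. Hence $b>0$.

Suppose that $b$ is not constant, and let $b_-<b_+$ be its extreme values. The first integral of~\eqref{equ:elastica} is $4b'^2=(b_+^2-b^2)(b^2-b_-^2)$. Over one minimal period, $b$ thus has exactly two critical points, and the total curvature is
\[
2\int_{b_-}^{b_+}\frac{2b\,db}{\sqrt{(b_+^2-b^2)(b^2-b_-^2)}}=2\pi.
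\]
The closed curve therefore consists of a single period, which contradicts the four-vertex theorem. We conclude that $b\equiv1$.

\underline{Step 2: the quantitative bound}. By~\eqref{equ:low} and Cauchy--Schwarz,
\[
\sum_{|m|\geq2}|u_m|\lesssim\|u\|_\infty\|u\|+\alpha\nu.
\]
For $m=\pm1$, we use that the curve is closed: $0=\av{e^{is}e^{i\phi}}=i\phi_{-1}+O(\|\phi\|^2)$. With~\eqref{equ:phi} and~\eqref{equ:phi_bound}, this gives $|u_{\pm1}|\lesssim\|u\|^2+\alpha^2\eps^2$. Hence
\[
\sum_m|u_m|\lesssim\|u\|_\infty\sum_m|u_m|+\alpha\nu,
\]
and Step 1 allows us to absorb the first term on the right.

The first three bounds in~\eqref{equ:consequences} now follow from~\eqref{equ:h_r} and~\eqref{equ:phi_bound}. For the last one, the second identity in~\eqref{equ:phi} gives
\[
\|\phi\|_\infty\lesssim\alpha\|v\|_\infty+\sum_{m\neq0}\frac{|v_m|+\alpha^2|N_m|}{|m|},
\]
and $1/|m|\leq10\alpha$ for every mode that is not low.
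\end{proof}

\subsection{Strong resonance and the density: Necessary Conditions IV}

From now on $K$ is not a disc, so that $\eps>0$.

\begin{lem}\label{lem:strong}
There is a mode $m_*>0$, of frequency $Y=m_*\alpha\geq4$, such that
\begin{equation}\label{equ:strong}
|\cos\Phi_{m_*}|\lesssim\alpha^2Y^{-5/4},\qquad\eps\lesssim\frac1Y,\qquad\sum_{\xi_m<Y}|v_m|^2\lesssim\eps^{5/2}.
\end{equation}
\end{lem}

\begin{proof}
By~\eqref{equ:apriori}, there is an absolute constant $C_1$ such that the part of $v$ with frequencies above $X=C_1/\eps$ has norm at most $\eps/4$. By Lemmas~\ref{lem:sparse} and~\ref{lem:low}, we also have $\|u+h\|\lesssim\alpha\eps^{3/2}$, and in particular $\|u+h\|\leq\eps/4$.

Call a resonant mode \emph{strong} if $|\cos\Phi_m|\leq C_2\alpha^2\xi_m^{-5/4}$, where $C_2$ is a large absolute constant. For a resonant mode that is not strong, \eqref{equ:main} gives $|v_m|\lesssim C_2^{-1}\xi_m^{1/4}|N_m|$. The part of $v$ carried by such modes, with frequency at most $X$, therefore has norm
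\[
\lesssim C_2^{-1}X^{1/4}\nu\lesssim C_2^{-1}\eps^{5/4}.
\]
Since $\eps\lesssim1$, we can fix $C_2$ so that this norm is at most $\eps/4$.

These three parts do not exhaust $v$, which has norm $\eps$. So there is a strong mode of frequency at most $X$. The smallest positive one satisfies~\eqref{equ:strong}.
\end{proof}

The next lemma transfers this information from the angle $\alpha$, which depends on $K$, to the density.

\begin{lem}\label{lem:transfer}
We have $|\delta-\Delta(\alpha)|\lesssim\alpha^5Y^{-5/2}$.
\end{lem}

\begin{proof}
We use~\eqref{equ:density}, together with $ij\gamma_j=(e^{i\phi})_{j-1}$. The denominator is $2\pi+O(\|\phi\|^2)$. Set $V_j=W_j/j^2$ for $j\neq0$, and $V_0=0$. Then $V_1=0$, and
\[
|V_j|\lesssim\min\Bigl(|j|\alpha^3,\frac\alpha{|j|}\Bigr)\leq\alpha^2.
\]
By~\eqref{equ:consequences}, we have $\|\phi\|\lesssim\alpha\eps$ and $\|e^{i\phi}-1-i\phi\|\lesssim\alpha^2\eps^{3/2}$. As $|\phi_{-m}|=|\phi_m|$, the numerator is
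\[
\sum_{m\neq0}|(e^{i\phi})_m|^2\,V_{1+m}=\sum_{m\geq1}|\phi_m|^2\,(V_{1+m}+V_{1-m})+O(\alpha^5\eps^{5/2}).
\]

For low modes, we use $|V_{1\pm m}|\lesssim m\alpha^3$. By~\eqref{equ:phi_bound} and Lemma~\ref{lem:low}, their contribution is $O(\alpha^5\nu^2)$.

For the other modes, write $V_j=\alpha^2f(j\alpha)$, where
\[
f(y)=\frac1{y^2}\Bigl(y\,\frac{\sin2\alpha}\alpha-\sin2y\Bigr).
\]
The function $f$ is odd, and $|f'(y)|\lesssim y^{-2}$ for $|y|\geq\frac1{20}$. Hence
\[
|V_{1+m}+V_{1-m}|=\alpha^2|f(\xi_m+\alpha)-f(\xi_m-\alpha)|\lesssim\alpha^3\xi_m^{-2}.
\]
For these modes, $|\phi_m|\lesssim\alpha(|v_m|+\alpha^2|N_m|)$. Separating $\xi_m<Y$ from $\xi_m\geq Y$ and using~\eqref{equ:strong}, their contribution is $O\bigl(\alpha^5(\eps^{5/2}+\eps^2Y^{-2})\bigr)$. We conclude with $\nu\lesssim\eps^{3/2}$ and $\eps\lesssim1/Y$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:rigidity}]
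Let $m=m_*$. Since $\delta=\Delta(a)$ and $\Delta'(y)=\frac2\pi\sin^2y$, Lemma~\ref{lem:transfer} gives $|a-\alpha|\lesssim\alpha^3Y^{-5/2}$. In particular, $ma\asymp Y$ and $ma\geq3$. By~\eqref{equ:N} and~\eqref{equ:strong},
\[
|D_m(\alpha)|\leq R_m|\cos\Phi_m|+m|\sin\alpha-\ell|\lesssim\alpha^2Y^{-1/4}+\alpha^2Y\eps^2\lesssim\alpha^2Y^{-1/4}.
\]
Finally, $D_m'(y)=-(m^2-1)\sin y\sin my$, so that
\[
|D_m(a)-D_m(\alpha)|\lesssim m^2\alpha\,|a-\alpha|\lesssim\alpha^2Y^{-1/2}.
\]
This proves~\eqref{equ:near_critical}.
\end{proof}

\begin{rem}
The proof also gives~\eqref{equ:near_critical} with $\alpha$ in place of $a$. Combined with the measure estimate below, this shows that the disc is the only convex solution for a set of \emph{perimetral} densities of positive measure as well.
\end{rem}

\section{Proof of the main result}\label{sec:proof}

By the symmetry $\delta\mapsto1-\delta$, it suffices to consider densities $\delta=\Delta(a)$ with $a\in(0,\frac\pi2)$.

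\begin{proof}[Proof of Theorem~\ref{thm:main}]\leavevmode

\underline{Point 1}. Let $U$ be the union over all $\eta>0$ of the open intervals of Proposition~\ref{prop:intervals}, Point 2. Fix $a\in(0,\frac\pi2)$ with $a/\pi$ irrational, and fix $\eta$ such that $2\eta<a<\frac\pi2-2\eta$. There are infinitely many reduced fractions $j/n$ with $|a/\pi-j/n|<n^{-2}$. For each of them, choose $m\in[n,2n)$ such that $mj\equiv\lfloor n/2\rfloor$ modulo $n$. Then $ma/\pi$ is within $5/m$ of a half-integer $l+\frac12$.

By~\eqref{equ:critical}, we get $|a-\alpha_{m,l}|\lesssim m^{-2}$. So, for infinitely many $m$, the set $U$ contains an interval of length $c/m^2$ at distance $O(m^{-2})$ from $\Delta(a)$, with constants depending only on $\eta$. Hence $\Delta(a)$ is not a density point of the complement of $U$. By Lebesgue's density theorem, $(0,\frac12)\setminus U$ has measure zero.

\underline{Point 2}. By~\eqref{equ:critical}, the critical angles with $m$ large are dense in $(0,\frac\pi2)$. It remains to apply Proposition~\ref{prop:intervals}, Point 1.

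\underline{Point 3, lower bound}. We use the branches with $l=1$. Let $\xi_*\approx4.4934$ be the root of $\cot\xi=1/\xi$ in $(\pi,\frac{3\pi}2)$. It is simple, so~\eqref{equ:critical} gives $\alpha_{m,1}=\xi_*/m+O(m^{-3})$. The densities $\Delta(\alpha_{m,1})$ are thus of order $m^{-3}$, and consecutive ones differ by an amount of order $m^{-4}$. By Proposition~\ref{prop:intervals}, each is the right endpoint of an interval of $\Fc$ whose length is of order $m^{-5}$. These intervals are disjoint for large $m$. Summing over $m\geq Cx^{-1/3}$, with $C$ large, gives $|\Fc\cap(0,x)|\gtrsim x^{4/3}$.

\underline{Point 3, upper bound}. We may assume that $x$ is small. Fix $A$ small and $m\geq\frac3{2A}$, and consider the $a\in[A,2A]$ such that $ma\geq3$. In~\eqref{equ:phase}, we then have $R\asymp mA$ and $d\Phi/da\asymp m$. Inequality~\eqref{equ:near_critical} forces $|\cos\Phi|\lesssim A^2(mA)^{-5/4}$. This confines $a$ to a set of measure $O\bigl(A^3(mA)^{-5/4}\bigr)$.

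Summing over $m\geq\frac3{2A}$ gives $O(A^2)$. Summing over dyadic scales, the $a\in(0,A)$ that satisfy~\eqref{equ:near_critical} for some $m\geq3/a$ form a set of measure $O(A^2)$. On $(0,A)$ we have $\Delta'\lesssim A^2$, so the image of this set under $\Delta$ has measure $O(A^4)$. Choose $A$ with $\Delta(A)=x$, so that $A\asymp x^{1/3}$. Theorem~\ref{thm:rigidity} then gives $|\Fc\cap(0,x)|\lesssim x^{4/3}$.

The last assertion of the theorem follows from Point 2 and from this upper bound.
\end{proof}

\end{document}
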